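# Gaussian white noise equivalence for nonparametric hidden Markov models, without identifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider hidden Markov models with finite state space and $\beta$-Hölder emission densities on $[0,1]^d$. For $\beta>d/2$ we prove that the whole model is asymptotically equivalent, in Le Cam's sense, to a Gaussian white noise experiment, and we show that this fails for $\beta\le d/2$. No identifiability condition is imposed. The approximation is uniform over a class containing singular transition matrices, coinciding emission densities, redundant states and independent data. It follows that under every prior the posterior is close in total variation, on average over the prior, to a posterior with Gaussian likelihood. A key step is an inversion inequality, valid at singular parameters, which bounds the distance between predictive densities given an arbitrarily long past by the distance between the densities of a fixed number of observations.

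## 1 Introduction

Hidden Markov models (HMMs) describe ordered data whose distribution switches between unobserved regimes. They are standard tools in speech recognition [29], genomics [33] and the study of animal behaviour [22].

We treat models with finitely many states and nonparametric emissions. An unobserved Markov chain on $\{1,\dots,R\}$ has transition matrix $Q$, and while it is in state $r$ the observation is drawn from an unknown density $f_r$.

Most of the theory assumes that $Q$ is invertible and that the $f_r$ are linearly independent. The parameters are then identifiable [13], and the emission densities can be estimated at minimax rates up to logarithms [9, 25]. Building on the parametric theory of [3], Moss and Rousseau [26] found the efficient information for $Q$ and proved a Bernstein–von Mises theorem for histogram priors. They used a cut posterior to recover the emissions and smoothing probabilities as well, because it is hard to make one procedure good for several aspects of the parameter at once.

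Much less is known when these assumptions fail or nearly fail, although this is unavoidable if the number of states is unknown. The likelihood ratio statistic for the number of states diverges [14], and overfitted posteriors need a separate analysis [15]. Minimax rates close to independence have been found for two states [1, 2], and recovery under colliding Gaussian emissions is studied in [28].

Each of these works concerns particular decision problems. The general question behind them is what information a sample from an HMM contains. Le Cam's theory [24] allows a complete answer: if two experiments are asymptotically equivalent, every procedure in one has a counterpart in the other with the same asymptotic risk, for all bounded losses. Equivalence with Gaussian white noise is known for regression [5, 20, 31], density estimation [27, 30], autoregression [17], ergodic diffusions [8] and Gaussian time series [16]. We know of no such theorem for an HMM with unknown emissions. Two obstacles stand out. The observations have infinite memory, and parameters far from each other can generate almost the same law, so that the model cannot be linearised.

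Our main result, Theorem 3, is a global equivalence between the nonparametric HMM and a Gaussian experiment, in which the joint density of a window of observations is seen in white noise. It holds for $\beta>d/2$, and Proposition 3 shows that this condition is sharp. We assume that transition probabilities and densities are bounded below, but we need no rank condition, no labelling convention, and only an upper bound on the number of states. Corollary 1 gives the resulting Gaussian approximation to the posterior under an arbitrary prior. Corollary 2 extends the local asymptotic normality of [26] from fixed directions at distance $n^{-1/2}$ to neighbourhoods of nonparametric size.

The proof has three parts. Theorem 1 is an inversion inequality which needs no identifiability. Its proof uses bounded division in an ideal of analytic functions, as in work on Bautin ideals [12], together with analyticity of the filter, which goes back to [19]. Proposition 2 shows that the predictive densities of all HMMs can be approximated by linear spaces almost as well as a single Hölder ball can. It is related to the bounds on widths of holomorphic images in [7]. Theorem S1 turns these facts into a Gaussian approximation, by embedding the data in a Brownian motion and correcting the score as it evolves until its quadratic variation is deterministic. Martingale embeddings were used for central limit theorems in [11], and completing a quadratic variation is a classical device [4]. The use of triangular factors to protect low frequencies comes from Reiß [31]. The passage from local to global equivalence follows Nussbaum [27], with a two-stage limit as in [8].

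**Organisation of the paper.** Section 2 introduces the model and the distance between experiments. Section 3 shows how to localise without identifiability, and Section 4 states the equivalence theorems and their consequences. Proofs are in Section 5. The supplement, whose items carry the prefix S, contains the general approximation theorem, two technical lemmas and the results that we quote.

## 2 Comparison of experiments for finite state space HMMs

### 2.1 Model and notation

Let $(X_t)_{t\in\mathbb Z}$ be a stationary Markov chain on $\{1,\dots,R\}$ with transition matrix $Q$ and invariant law $p_Q$. Given the chain, the $Y_t$ are independent and $Y_t$ has Lebesgue density $f_{X_t}$ on $\mathcal Y=[0,1]^d$. We write $f=(f_1,\dots,f_R)$ and $\theta=(Q,f)$. The law of the process is $P_\theta$, and $\mathcal E_n$ is the experiment of observing $Y_{1:n}$.

For vectors $\nu,x_1,\dots,x_t$ of length $R$, put $G_0=1$ and
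$$G_t(\nu,Q,x_{1:t})=\nu^\top \operatorname{diag}(x_1)\,Q\operatorname{diag}(x_2)\cdots Q\operatorname{diag}(x_t)\mathbf 1 .$$
The density of $t$ consecutive observations is $g^{(t)}_\theta(y_{1:t})=G_t(p_Q,Q,f(y_1),\dots,f(y_t))$. The predictive density is $p_\theta(y_t\mid y_{1:t-1})=g^{(t)}_\theta/g^{(t-1)}_\theta$.

**Assumption 1.** For fixed $\beta>0$, $L>1$ and $0<q<1/R$, the parameter set $\Theta$ consists of all $\theta$ such that
$$Q_{rs}\ge q,\qquad f_r\ge q,\qquad \|f_r\|_{C^\beta}\le L\qquad\text{for all } r,s .$$

Here $\|\cdot\|_{C^\beta}$ is the usual Hölder norm, which dominates the supremum norm. Assumption 1 is in force throughout. The set $\Theta$ is convex, and compact for the supremum norm, and all predictive densities lie in $[q,L]$. By splitting states, $\Theta$ also contains the models with fewer than $R$ states whose transition probabilities are at least $Rq$.

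We localise with the pseudometric
$$D(\theta,\theta')=\sup_{t\ge1}\ \sup_{y_{1:t}}\ |p_\theta(y_t\mid y_{1:t-1})-p_{\theta'}(y_t\mid y_{1:t-1})| ,$$
and write $B(\theta_0,\gamma)=\{\theta\in\Theta: D(\theta,\theta_0)\le\gamma\}$. On this ball,
$$|g^{(l)}_\theta/g^{(l)}_{\theta_0}-1|\le Cl\gamma\qquad\text{whenever } l\gamma\le1. \tag{1}$$

We set $\rho=1-q$. Constants $C$ may depend on $R,d,\beta,q,L$, and on $\epsilon$ or $a$ where these occur. Statements are made for $n$ larger than such a constant.

### 2.2 Le Cam's distance: a two-sided version

Let $\mathcal E=(P_\theta)$ and $\mathcal F=(P'_\theta)$ be experiments on standard Borel spaces. For $\Theta'\subset\Theta$ define
$$\Delta^*_{\Theta'}(\mathcal E,\mathcal F)=\inf_{K,K'}\ \sup_{\theta\in\Theta'}\big\|P_\theta(dx)K(x,dz)-P'_\theta(dz)K'(z,dx)\big\|_{TV},$$
where $K,K'$ are Markov kernels which do not depend on $\theta$. This is a variant of Le Cam's insufficiency [23]. Taking marginals shows that it dominates Le Cam's distance $\Delta$. We omit the subscript when $\Theta'=\Theta$, and use three elementary properties.

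**(D1)** By composition of kernels, $\Delta^*$ satisfies the triangle inequality. It vanishes between an experiment and its reduction to a sufficient statistic. On a common sample space it is at most $\sup_\theta\|P_\theta-P'_\theta\|_{TV}$.

**(D2)** Suppose that two experiments begin with the same observation $U$, and let $\tau(U)$ take finitely many values. When $\tau(U)=\tau$, they continue with observations from $\mathcal E^\tau$ and $\mathcal F^\tau$ respectively. If $\Delta^*_{\Theta_\tau}(\mathcal E^\tau,\mathcal F^\tau)\le\delta$ for all $\tau$, and $P_\theta(\theta\notin\Theta_{\tau(U)})\le\delta'$ for all $\theta$, then the two experiments are within $\delta+\delta'$. To see this, keep $U$ and apply the kernels indexed by $\tau(U)$.

**(D3)** Let $\xi$ denote standard white noise on a separable Hilbert space. The experiments $\mu_\theta+\xi$ and $\mu'_\theta+\xi$ are within $\sup_\theta\|\mu_\theta-\mu'_\theta\|$. They are at distance zero, even on different spaces, if $\|\mu_\theta-\mu_{\theta'}\|=\|\mu'_\theta-\mu'_{\theta'}\|$ for all $\theta,\theta'$. For the latter, subtract a known shift, project on the span of the signals and apply an isometry.

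## 3 Localisation without identifiability

### 3.1 An inversion inequality

The inversion inequalities of [9, 26] recover the emissions from $g^{(3)}_\theta$, and necessarily break down at singular parameters. The predictive density can always be recovered.

**Theorem 1.** *There are an integer $k$, depending only on $R$, and a constant $C=C(R,q,L)$ such that for all $\theta,\theta'\in\Theta$,*
$$D(\theta,\theta')\le C\,\|g^{(k)}_\theta-g^{(k)}_{\theta'}\|_\infty .$$

The letter $k$ keeps this meaning from now on.

**Remark 1.** By the chain rule, the Kullback–Leibler divergence between the laws of $Y_{1:n}$ is at most $nD(\theta,\theta')^2/q$, and hence at most $Cn\|g^{(k)}_\theta-g^{(k)}_{\theta'}\|_\infty^2$. A bound of this kind, for two states and a finite alphabet near independence, is a main tool in [1].

### 3.2 Pilot estimation and linear approximation

Let $\gamma_n=n^{-\beta/(2\beta+d)}(\log n)^{k+5}$. The next result says that the predictive density can be estimated at the $d$-dimensional rate, uniformly over all pasts and all parameters.

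**Proposition 1.** *Suppose that we observe either $Y_{1:N}$ with $n/3\le N\le n$, or $\sqrt{cn}\,g^{(k)}_\theta+\xi$ in $L^2(\mathcal Y^k)$ for a fixed $c>0$. There is an estimator $\hat\theta$, taking finitely many values in $\Theta$, such that $D(\hat\theta,\theta)\le\gamma_n$ with probability at least $1-1/n$ under every $\theta\in\Theta$.*

In place of a tangent space we use the following approximation, whose constant does not depend on the length of the past.

**Proposition 2.** *Let $0<a<\beta/d$. For all integers $m,K\ge1$ there is a linear space of bounded measurable functions on $\mathcal Y^m$, of dimension at most $CK$, which approximates every $p_\theta(y_m\mid y_{1:m-1})$, $\theta\in\Theta$, within $CK^{-a}$ in supremum norm.*

## 4 Gaussian approximation

### 4.1 Local equivalence

Let $m$ be an integer with $\log^2n\le m\le2\log^2n$, and abbreviate $p_\theta=p_\theta(y_m\mid y_{1:m-1})$. Let $\mathcal U$ be the space of $u\in L^2(\mathcal Y^m)$ with integral zero, for which integrating out the first or the last variable gives the same function $\bar u$ of $m-1$ variables. By stationarity, $u_\theta=g^{(m)}_\theta-1$ belongs to $\mathcal U$. Define
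$$M_\theta u=\frac{u-\bar u(y_{1:m-1})\,p_\theta}{\sqrt{g^{(m)}_\theta}},\qquad J_\theta(u)=\|M_\theta u\|_2^2=\int\frac{u^2}{g^{(m)}_\theta}-\int\frac{\bar u^2}{g^{(m-1)}_\theta}.$$

For a bounded nonnegative quadratic form $A$ on $\mathcal U$, let $\mathcal N(A)$ be the experiment of observing $A^{1/2}u_\theta+\xi$. By (D3), independent observations from $\mathcal N(A)$ and $\mathcal N(A')$ are together equivalent to $\mathcal N(A+A')$.

**Theorem 2.** *Let $\beta>d/2$ and $\epsilon>0$. For all $\theta_0\in\Theta$ and $\gamma\ge n^{-\beta/(2\beta+d)}$,*
$$\Delta^*_{B(\theta_0,\gamma)}\big(\mathcal E_n,\ \mathcal N(nJ_{\theta_0})\big)\le Cn^{1/2+\epsilon}\gamma^2 .$$

**Remark 2.** With $r_\theta=p_\theta/p_{\theta_0}-1$, we have
$$M_{\theta_0}(u_\theta-u_{\theta_0})=\frac{g^{(m-1)}_\theta}{g^{(m-1)}_{\theta_0}}\ r_\theta\sqrt{g^{(m)}_{\theta_0}} . \tag{2}$$
By (1) and (D3), the same bound therefore holds for the experiment
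$$dZ(y_{1:m})=2\sqrt{p_\theta(y_m\mid y_{1:m-1})\;g^{(m-1)}_{\theta_0}(y_{1:m-1})}\;dy+n^{-1/2}\,dW(y_{1:m}).$$
This is the square root of the predictive density in white noise, with each past weighted by its frequency.

### 4.2 Global equivalence

Let $J^\circ(u)$ be the squared $L^2(\mathcal Y^k)$ norm of the marginal of $u$ on $k$ consecutive variables. Then $\mathcal N(cnJ^\circ)$ is equivalent to observing $\sqrt{cn}\,g^{(k)}_\theta+\xi$.

**Lemma 1.** *There is $c>0$ such that, for all $\theta,\theta'\in\Theta$ and $u\in\mathcal U$:*

1. *$\int u^2/g^{(m)}_\theta\le16m^2J_\theta(u)$;*
2. *$J_\theta(u)\ge5cJ^\circ(u)$;*
3. *$|J_{\theta'}(u)-J_\theta(u)|\le Cm^2D(\theta,\theta')J_\theta(u)$, provided that $m^2D(\theta,\theta')\le1$.*

We can now let the Gaussian experiment choose its own centre.

**Definition 1.** Take $m=\lceil\log^2n\rceil$. In the experiment $\mathcal G_n$ we first observe $Z_1=\sqrt{cn}\,g^{(k)}_\theta+\xi_1$, and compute the estimator $\hat\theta=\hat\theta(Z_1)$ of Proposition 1. We then observe $Z_2$ from $\mathcal N(nJ_{\hat\theta}-cnJ^\circ)$, with independent noise.

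The likelihood in $\mathcal G_n$ is
$$\exp\Big\{S(u_\theta)-\frac n2J_{\hat\theta}(u_\theta)\Big\}, \tag{3}$$
where $S$ is a linear process computed from $Z=(Z_1,Z_2)$. This is exactly the form of the likelihood in $\mathcal N(nJ_{\theta_0})$, with $\theta_0=\hat\theta$.

**Theorem 3.** *Let $\beta>d/2$. For every $\epsilon>0$,*
$$\Delta(\mathcal E_n,\mathcal G_n)\le\Delta^*(\mathcal E_n,\mathcal G_n)\le C\,n^{-\frac{2\beta-d}{4\beta+2d}+\epsilon}.$$

Up to $\epsilon$, the exponent is the one shown in [30] to be exact for density estimation with $d=1$ and $1/2<\beta\le1$. The condition on $\beta$ is needed even near identifiable parameters, as we show by adapting the argument of [6].

**Proposition 3.** *Let $\beta\le d/2$, and let $\theta_0\in\Theta$ satisfy $\inf f_{0,1}>q$ and $\|f_{0,1}\|_{C^\beta}<L$. Then $\liminf_n\Delta(\mathcal E_n,\mathcal G_n)>0$, even on the submodel in which only $f_1$ differs from its value at $\theta_0$.*

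### 4.3 Approximation of posterior distributions

For a prior $\Pi$ on $\Theta$, let $\Pi_{\mathcal G}(\cdot\mid Z)$ be the posterior obtained from the likelihood (3). Write $\delta_n$ for twice the bound in Theorem 3.

**Corollary 1.** *Let $\beta>d/2$. There is a randomised statistic $Z$ of $Y_{1:n}$ with the following properties.*

1. *Under every $\theta\in\Theta$, the law of $Z$ is within $\delta_n$ in total variation of its law in $\mathcal G_n$.*
2. *For every prior $\Pi$ on $\Theta$, possibly depending on $n$,*
$$\int E_\theta\big\|\Pi(\cdot\mid Y_{1:n})-\Pi_{\mathcal G}(\cdot\mid Z)\big\|_{TV}\,\Pi(d\theta)\le2\delta_n .$$

**Remark 3.** The second statement concerns the joint posterior of $Q$ and all the emission densities. It is an average over the prior, and is not asserted for each fixed $\theta$. The first statement is uniform in $\theta$. It implies that coverage and contraction properties proved for $\Pi_{\mathcal G}$ in the Gaussian experiment remain valid when $Z$ is computed from HMM data.

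### 4.4 Examples: linear and singular neighbourhoods

Let $S_{\theta_0}h$ be the limit, as $t\to\infty$, of the derivative of $\log p_\theta(Y_0\mid Y_{1-t:-1})$ at $\theta_0$ in the direction $h$. This is the score whose norm governs local asymptotic normality in [26].

**Corollary 2.** *Under the conditions of Theorem 2, the restriction of $\mathcal E_n$ to $\{\theta\in\Theta:\|\theta-\theta_0\|_\infty\le\gamma\}$ is within $Cn^{1/2+\epsilon}\gamma^2$ of the linear Gaussian shift $\sqrt n\,S_{\theta_0}(\theta-\theta_0)+\xi$ in $L^2(P_{\theta_0})$.*

At a singular parameter, $B(\theta_0,\gamma)$ is much larger than this neighbourhood. Suppose that all $f_{0,r}$ equal $1$, so that the data are independent under $\theta_0$. Then $g^{(m)}_\theta$ is the sum over $T\subset\{1,\dots,m\}$ of the mutually orthogonal functions
$$u_{\theta,T}(y)=E_\theta\prod_{t\in T}\big(f_{X_t}(y_t)-1\big).$$
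The operator $M_{\theta_0}$ keeps the terms with $m\in T$. Thus $\mathcal N(nJ_{\theta_0})$ amounts to observing these functions in independent white noises of level $n^{-1/2}$.

For $R=2$, write $p_Q=(\pi_1,\pi_2)$ and $\psi=\pi_1f_1+\pi_2f_2-1$. The term at lag $l$ is
$$u_{\theta,\{m-l,m\}}=\psi\otimes\psi+\pi_1\pi_2(1-Q_{12}-Q_{21})^l\,(f_1-f_2)\otimes(f_1-f_2).$$
Inference near independence, including testing for a second state, is therefore a problem about low-rank matrices and tensors in Gaussian noise.

## 5 Proofs of main results

Lemma S1 collects the properties of the filter used below. We write $\Pi_j$ for the $L^2(\mathcal Y)$ projection onto functions which are polynomials of degree at most $\beta$ on each dyadic cube of side $2^{-j}$, and set $\Pi_{-1}=0$. We use two standard facts:

- $\|f_r-\Pi_jf_r\|_\infty\le C2^{-j\beta}$.
- The range of $\Pi_j-\Pi_{j-1}$ has an orthonormal basis of at most $C2^{jd}$ functions, bounded by $C2^{jd/2}$, of which at most $C$ are nonzero at any point.

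### 5.1 Proof of Theorem 1: The inversion inequality

*Reduction to finitely many variables.* Given $\theta,\theta'$, let $x(y)=(f(y),f'(y))\in[q,L]^{2R}$. Choose points $y^i$ such that the $x(y^i)$ form a basis of maximal volume for the span of $\{x(y):y\in\mathcal Y\}$. By Cramer's rule, every $x(y)$ has coordinates in $[-1,1]$ in this basis.

Repeating points if necessary, we obtain a $2R\times2R$ matrix $U$ with columns $x(y^i)$ such that $x(y)=Uc(y)$ and $|c(y)|_\infty\le1$. The vector
$$\vartheta=(p_Q,p_{Q'},Q,Q',U)$$
lies in a fixed compact set $\mathcal K$, defined by the bounds of Assumption 1.

*An ideal.* Now regard the entries of $\vartheta=(\nu,\nu',Q,Q',U)$ as free complex variables. For $c_1,\dots,c_t\in\mathbb R^{2R}$, write $Uc_s=(x_s,x'_s)$ and consider the polynomials
$$G_t=G_t(\nu,Q,x_{1:t}),\qquad G'_t=G_t(\nu',Q',x'_{1:t}).$$
For a word $w\in\{1,\dots,2R\}^t$, let $\Delta_w(\vartheta)$ be $G_t-G'_t$ with $c_s$ equal to the $w_s$-th unit vector.

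By Hilbert's basis theorem, the ideal generated by all the $\Delta_w$ is generated by those of length at most some $k=k(R)$. By multilinearity, this ideal contains $G_t-G'_t$ for every choice of $c_{1:t}$.

*Bounded division.* Fix $\vartheta_0\in\mathcal K$, with last component $U_0$. Call $c$ admissible if $|c|_\infty\le1$ and $U_0c\in[q/2,2L]^{2R}$. By Lemma S1(b), there is a complex neighbourhood of $\vartheta_0$ on which
$$H=\frac{G_t}{G_{t-1}}-\frac{G'_t}{G'_{t-1}}=\frac{G_t-G'_t}{G_{t-1}}-\frac{G'_t\,(G_{t-1}-G'_{t-1})}{G_{t-1}G'_{t-1}}$$
has nonvanishing denominators and is bounded by $C$. Neither the neighbourhood nor the bound depends on $t$ or on the admissible $c_{1:t}$.

The second expression shows that the germ of $H$ at $\vartheta_0$ lies in the ideal. By Cartan's theorem (Section S3), on a smaller neighbourhood,
$$|H(\vartheta)|\le C(\vartheta_0)\max_{|w|\le k}|\Delta_w(\vartheta)| \tag{4}$$
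for all $t$ and all admissible $c_{1:t}$. Shrink the neighbourhood so that, for real $\vartheta$ in it, every $c$ with $|c|_\infty\le1$ and $Uc\in[q,L]^{2R}$ is admissible. Finitely many such neighbourhoods cover $\mathcal K$.

Apply (4) to the vector $\vartheta$ built from $\theta,\theta'$, with $c_s=c(y_s)$. The left side is the difference of the predictive densities at $y_{1:t}$. Each $\Delta_w(\vartheta)$ is a value of $g^{(l)}_\theta-g^{(l)}_{\theta'}$ for some $l\le k$. Integrating out $k-l$ variables bounds this by $\|g^{(k)}_\theta-g^{(k)}_{\theta'}\|_\infty$. ∎

### 5.2 Proof of Proposition 1

Expand $g^{(k)}_\theta$ in the tensor product of the bases above, with levels $\mathbf j=(j_1,\dots,j_k)$ and $|\mathbf j|=\sum_ij_i$. It is a convex combination of products of emission densities. Its component at level $\mathbf j$ therefore has supremum norm at most $C2^{-\beta|\mathbf j|}$.

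Choose $\ell$ with $2^\ell\asymp n^{1/(2\beta+d)}$. We claim that, with probability at least $1-1/n$, all coefficients with $|\mathbf j|\le\ell$ can be estimated within $\eta=C\log^4n/\sqrt n$. There are at most $n^2$ of them, so in white noise this follows from the Gaussian tail bound.

In the HMM we average $\psi(Y_{t-k+1:t})$ over $t$, for each basis function $\psi$. These terms are bounded by $C\sqrt n$. Given $Y_{1:t-2m}$, their second moment is at most $L^k$, and by Lemma S1(c) their mean is within $C\rho^m$ of $\int\psi g^{(k)}_\theta$.

Split the times into residue classes modulo $2m$. In each class the conditionally centred terms are martingale differences. By Freedman's inequality, their sum exceeds $\sqrt n\log^2n$ in absolute value with probability at most $2e^{-\log^2n/C}$. A union bound proves the claim.

The resulting estimate $\hat g$ satisfies
$$\|\hat g-g^{(k)}_\theta\|_\infty\le C\ell^k\big(2^{d\ell/2}\eta+2^{-\beta\ell}\big)\le C\gamma_n/\log n .$$
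Let $\hat\theta$ minimise $\|\hat g-g^{(k)}_{\theta'}\|_\infty$ over a finite $1/n$-net of $\Theta$, and apply Theorem 1. ∎

### 5.3 Proof of Proposition 2: Linear approximation

Identify $\theta$ with $(p_Q,Q,f)$, and let $\Pi_j$ act as the identity on the first two components. For $j\ge0$ its range has dimension at most $K_j=C_02^{jd}$, with $C_0\ge2$.

For a triple $z=(\nu,Q,f)$, let $F(z)$ be the function $y_{1:m}\mapsto G_m/G_{m-1}$, evaluated at $x_s=f(y_s)$. Thus $F(\theta)=p_\theta$. By Lemma S1(b), $F$ is holomorphic and bounded by $C$ within supremum distance $\delta$ of $\Theta$, uniformly in $m$ and $y_{1:m}$.

Fix $b\in(a,\beta/d)$, and put $h_j=(\Pi_j-\Pi_{j-1})\theta$ for $j>j_0$. We choose $j_0$ so large that
$$\sum_{j>j_0}K_j^b\|h_j\|_\infty\le\delta/4\qquad\text{for all }\theta\in\Theta .$$
By compactness, $\Theta$ is covered by finitely many sets, each with a centre $\theta^\circ\in\Theta$, on which $h_{j_0}:=\Pi_{j_0}(\theta-\theta^\circ)$ satisfies $K_{j_0}^b\|h_{j_0}\|_\infty\le\delta/4$. It suffices to treat one such set.

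The function
$$(\zeta_j)_{j\ge j_0}\mapsto F\Big(\Pi_{j_0}\theta^\circ+\sum_{j\ge j_0}\zeta_jh_j\Big)$$
is holomorphic and bounded for $|\zeta_j|\le K_j^b$, because its argument stays within $3\delta/4$ of $\theta^\circ$. For a finitely supported multi-index $\alpha$, let $F_\alpha$ be the Taylor coefficient of $\zeta^\alpha$, and write $K^\alpha=\prod_jK_j^{\alpha_j}$. Two facts hold.

- Cauchy's inequalities give $\|F_\alpha\|_\infty\le C(K^\alpha)^{-b}$.
- $F_\alpha$ is a fixed multilinear map evaluated at $\alpha_j$ copies of each $h_j$. It therefore lies in a space of bounded functions of dimension at most $K^\alpha$, which does not depend on $\theta$.

For every $\eta>0$ we have $\sum_\alpha(K^\alpha)^{-\eta}=\prod_j(1-K_j^{-\eta})^{-1}<\infty$. In particular $\sum_\alpha F_\alpha$ converges absolutely. Truncating in $j$ and passing to the limit shows that its sum is $p_\theta$.

Keep the terms with $K^\alpha\le N$. They lie in a space of dimension at most $\sum_{K^\alpha\le N}K^\alpha\le CN^{1+\eta}$, and the other terms sum to at most $CN^{-b+\eta}$. Take $N=K^{1/(1+\eta)}$, with $\eta$ so small that $(b-\eta)/(1+\eta)\ge a$. ∎

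### 5.4 Proof of Lemma 1

We work in $L^2(g^{(m)}_\theta)$. Put $w=u/g^{(m)}_\theta$ and $s=(u-\bar up_\theta)/g^{(m)}_\theta$, so that $\|s\|^2=J_\theta(u)$. The operator
$$(\mathcal P\eta)(y_{1:m})=\int\eta(y_{2:m},y)\,p_\theta(y\mid y_{2:m})\,dy$$
is a Markov operator which preserves $g^{(m)}_\theta$, and so is a contraction. Since the two marginals of $u$ agree, $\int\eta\,\bar up_\theta=\int(\mathcal P\eta)u$. Hence $\langle\eta,w\rangle=\langle\eta,s\rangle+\langle\mathcal P\eta,w\rangle$, and by iteration
$$\langle\eta,w\rangle=\sum_{i=0}^{2m-1}\langle\mathcal P^i\eta,s\rangle+\langle\mathcal P^{2m}\eta,w\rangle . \tag{5}$$
If $\eta$ has mean zero and depends on the last $l$ variables, Lemma S1(c) gives
$$\|\mathcal P^i\eta\|\le C(\rho^{i-l}+m\rho^m)\|\eta\|\qquad(l\le i\le2m). \tag{6}$$

For part 1, take $\eta=w$ and $l=m$. Then (5) and (6) give $\|w\|^2\le2m\|w\|\|s\|+\frac12\|w\|^2$.

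For part 2, let $\eta$ be the marginal of $u$ on the last $k$ variables, divided by $g^{(k)}_\theta$. Then $\langle\eta,w\rangle=\|\eta\|^2\ge L^{-k}J^\circ(u)$. By (6) and part 1, the right side of (5) is at most $C\|\eta\|\|s\|$. So $J^\circ(u)\le CJ_\theta(u)$.

For part 3, (1) gives the pointwise bound
$$|M_{\theta'}u-M_\theta u|\le CmD(\theta,\theta')\,\frac{|u|+|\bar u|p_\theta}{\sqrt{g^{(m)}_\theta}} .$$
The right side has $L^2$ norm at most $CmD(\theta,\theta')\|w\|$, and we conclude by part 1. ∎

### 5.5 Proof of Theorem 2: Local equivalence

We may assume that $\gamma\le n^{-1/4}$. Let $\bar P_\theta$ be the law under which $Y_{1:m-1}$ has density $g^{(m-1)}_{\theta_0}$ and each later $Y_t$ is drawn from $p_\theta(\cdot\mid Y_{t-m+1:t-1})$. By (1) and Lemma S1(a), its density relative to $P_\theta$ is $\exp\{O(m\gamma+n\rho^m)\}$. We may therefore replace $P_\theta$ by $\bar P_\theta$ at a cost $Cm\gamma$.

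We apply Theorem S1 with $P_0=\bar P_{\theta_0}$, $\mu=g^{(m)}_{\theta_0}$, $\lambda=3m$, the functions $r_\theta$ of Remark 2, and $\gamma/q$ in place of $\gamma$. Condition A is immediate. Condition B follows from Lemma S1(c), by conditioning first on $Y_{1:t-2m}$.

To verify condition C, fix $a\in(1/2,\beta/d)$. Proposition 2 gives approximations $r^j_\theta$, from spaces of dimension at most $C2^j$, with $\|r_\theta-r^j_\theta\|_\infty\le C2^{-ja}$. Let $j_1$ be the least integer with $2^{-j_1a}\le\gamma$. Choose $j_2>j_1$ so that the error at $j_2$ is at most $\gamma^2/2$. By telescoping,
$$r^{j_2}_\theta=\sum_{j=j_1}^{j_2}v_j,\qquad\|v_j\|_\infty\le C2^{-ja},$$
where $v_j$ lies in a space of dimension at most $C2^j$ which does not depend on $\theta$.

By John's theorem (Section S3), we can write $v_j=\langle c_j,\phi_j\rangle$ with $|c_j|\le1$. Here $\phi_j$ does not depend on $\theta$, and $|\phi_j|\le\kappa_j=C2^{j(1/2-a)}$. Put $\kappa=\sum_j\kappa_j\le C\gamma^{1-1/(2a)}$, and concatenate:
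$$c=\big(\sqrt{\kappa_j/\kappa}\;c_j\big)_j,\qquad\phi=\big(\sqrt{\kappa/\kappa_j}\;\phi_j\big)_j .$$
Then $r^{j_2}_\theta=\langle c,\phi\rangle$, $|c|\le1$ and $|\phi|\le\kappa$. Finally, centre $\phi$ by subtracting $\int\phi\,p_{\theta_0}\,dy_m$. This operation fixes $r_\theta$, and at most doubles $\kappa$ and the approximation error. Condition C follows.

Theorem S1 now shows that the distance to the experiment $\sqrt n\,r_\theta+\xi$ in $L^2(\mu)$ is at most
$$Cm^5\big(\gamma^{1-1/(2a)}+\sqrt n\gamma^2\big).$$
The lower bound on $\gamma$ is equivalent to $\gamma^{1-d/(2\beta)}\le\sqrt n\gamma^2$. For $a$ close enough to $\beta/d$, the display is therefore at most $Cn^{1/2+\epsilon}\gamma^2$. By (1), (2) and (D3), passing to $\mathcal N(nJ_{\theta_0})$ costs a further $Cm\sqrt n\gamma^2$. ∎

### 5.6 Proof of Theorem 3: Global equivalence

We first record a consequence of (D3). Suppose that $A$ is positive definite, that $|A'-A|\le\delta A$ with $\delta\le1/2$, and that $A(u_\theta-u_0)\le b^2$ on $\Theta'$ for some fixed $u_0\in\mathcal U$. Then
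$$\Delta^*_{\Theta'}(\mathcal N(A),\mathcal N(A'))\le\delta b . \tag{7}$$
Indeed, in the inner product $A$, the form $A'$ is represented by $\mathrm{Id}+X$ with $\|X\|\le\delta$. The signals $u_\theta-u_0$ and $(\mathrm{Id}+X)^{1/2}(u_\theta-u_0)$ differ by at most $\delta b$.

Let $N=\lfloor(n-m)/2\rfloor$. Split the sample into its first $N$ observations, a gap, and its last $N$ observations. Let $\check\theta$ be the estimator of Proposition 1 computed from the first block.

*Step 1: removing the gap.* Suppose that $D(\check\theta,\theta)\le\gamma_n$. Write $\log(g^{(n)}_\theta/g^{(n)}_{\check\theta})$ as a sum of logarithms of ratios of predictive densities, and vary the observations in the gap.

The terms before the gap do not change. The terms in the gap, and the next $m$ terms, are each $O(\gamma_n)$. Every later term changes by $O(\rho^m)$, by Lemma S1(a). The conditional laws of the gap given the two blocks, under $\theta$ and under $\check\theta$, are therefore within $Cm\gamma_n$.

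Deleting the gap, and regenerating it under $\check\theta$, shows that $\mathcal E_n$ is within $Cm\gamma_n+1/n$ of observing the two blocks only. By Lemma S1(c), these can be made independent at a cost $C\rho^m$.

*Step 2: replacing the second block.* By (D2) and Theorem 2, we may replace the second block by $\mathcal N(NJ_{\check\theta})$, at a cost $Cn^{1/2+\epsilon}\gamma_n^2$. Lemma 1 gives $cnJ^\circ\le\frac N2J_{\check\theta}$. This observation is thus equivalent to $Z_1$ together with an observation from $\mathcal N(NJ_{\check\theta}-cnJ^\circ)$. Note that $Z_1$ is independent of the first block.

*Step 3: changing the centre.* Let $\hat\theta=\hat\theta(Z_1)$. With probability at least $1-2/n$, the true parameter lies in $B(\check\theta,\gamma_n)\cap B(\hat\theta,\gamma_n)$. On this set, (2) gives $J_{\check\theta}(u_\theta-u_{\check\theta})\le C\gamma_n^2$.

By Lemma 1, we can apply (7) with $\delta=Cm^2\gamma_n$ and $b=C\sqrt n\gamma_n$. Together with (D2), this replaces the last observation by one from $\mathcal N(NJ_{\hat\theta}-cnJ^\circ)$, at a cost $Cm^2\sqrt n\gamma_n^2$.

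*Step 4: replacing the first block.* The first block is now independent of the Gaussian observations, so we may regard it as observed last. By (D2) and Theorem 2, centred at $\hat\theta$, we replace it by $\mathcal N(NJ_{\hat\theta})$. Merging the last two observations gives $\mathcal N(2NJ_{\hat\theta}-cnJ^\circ)$. Finally, (7) with $\delta=Cm/n$ and (D2) replace $2N$ by $n$.

We have reached $\mathcal G_n$, at a total cost of at most $Cn^{1/2+\epsilon}\gamma_n^2$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

### 5.7 Proofs of Corollaries 1 and 2

*Corollary 1.* Choose kernels $K,K'$ which achieve $\delta_n$ in the definition of $\Delta^*$, and draw $Z$ from $K(Y_{1:n},\cdot)$. The first statement follows by taking marginals.

Integrating over $\Pi$ gives two laws $\mathbb Q,\mathbb Q'$ for $(\theta,Y_{1:n},Z)$ which are within $\delta_n$. The conditional law of $\theta$ given $(Y_{1:n},Z)$ is $\Pi(\cdot\mid Y_{1:n})$ under $\mathbb Q$, and $\Pi_{\mathcal G}(\cdot\mid Z)$ under $\mathbb Q'$. Let $\mathbb Q''$ combine the marginal of $(Y_{1:n},Z)$ under $\mathbb Q$ with the conditional law under $\mathbb Q'$. The integral to be bounded equals
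$$\|\mathbb Q-\mathbb Q''\|_{TV}\le\|\mathbb Q-\mathbb Q'\|_{TV}+\|\mathbb Q'-\mathbb Q''\|_{TV}\le2\delta_n .\qquad∎$$

*Corollary 2.* Let $h=\theta-\theta_0$ and $\varphi_t(z)=\log p_{\theta_0+zh}(y_0\mid y_{1-t:-1})$ for $z\in[0,1]$. Lemma S1(b), Cauchy's inequalities and the smoothness of $Q\mapsto p_Q$ give $|\varphi_t'|\le C\|h\|_\infty$ and $|\varphi''_t|\le C\|h\|_\infty^2$, uniformly in $t$ and $y$. In particular $D(\theta,\theta_0)\le C\gamma$.

For $t\ge m$, Lemma S1(a) gives $|\varphi_t-\varphi_m|\le C\rho^m$. A difference quotient with step $\rho^{m/2}$ then yields $|\varphi_t'(0)-\varphi_m'(0)|\le C\rho^{m/2}$. So $S_{\theta_0}h$ exists, and uniformly
$$r_\theta=e^{\varphi_m(1)-\varphi_m(0)}-1=S_{\theta_0}h+O(\gamma^2).$$
Section 5.5 compared $\mathcal E_n$ with $\sqrt n\,r_\theta+\xi$, and (D3) completes the proof. ∎

### 5.8 Proof of Proposition 3

Fix a large $M$ and divide $\mathcal Y$ into $K\sim Mn$ congruent cubes. Take a smooth function supported inside the unit cube, with integral $0$ and $L^2$ norm $1$. Let $\psi_i$ be its copy on the $i$-th cube, with unchanged height. For $\sigma\in\{\pm1\}^K$ put
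$$f_1=f_{0,1}+c_0K^{-1/2}\sum_i\sigma_i\psi_i .$$
Since $\beta\le d/2$, these parameters lie in $\Theta$ for a small $c_0$ which does not depend on $M$. Give $\sigma$ the uniform prior, and say that a guess $\hat\sigma\in\{\pm1\}^K$ succeeds if $\sum_i\sigma_i\hat\sigma_i>0$.

In $\mathcal G_n$, testing $Z_1$ against the $\psi_i$ in its first variable gives independent observations $\sigma_ic_1\sqrt n/K+N(0,1)$, with $c_1>0$. Guess their signs. By the central limit theorem, the probability of success tends to $\Phi(c_1\sqrt{2/(\pi M)})$, where $\Phi$ is the standard normal distribution function.

In $\mathcal E_n$, reveal the hidden states as well. The $\sigma_i$ are then independent a posteriori. Their means are at most $CK^{-1/2}N_i$ in absolute value, where $N_i$ is the number of observations in cube $i$. For any guess, $\sum_i\sigma_i\hat\sigma_i$ thus has posterior mean at most $CnK^{-1/2}$. The empty cubes make its variance at least $K-n$. By the Berry–Esseen theorem, the probability of success is at most $\Phi(C/M)+o(1)$.

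For large $M$ the first limit is strictly larger. The difference is a lower bound for $\liminf_n\Delta(\mathcal E_n,\mathcal G_n)$. ∎

## 6 Conclusion and discussion

For $\beta>d/2$, all decision problems with bounded loss in the nonparametric HMM reduce to one Gaussian experiment. Its signal is linear in the joint density of a window of observations, so the singularities of the model appear only in the geometry of the set $\{g^{(m)}_\theta:\theta\in\Theta\}$. Estimating $Q$, estimating the emissions and choosing the number of states can all be studied there, and no further analysis of the filter is required.

The results have some limits. The kernels constructed here are theoretical objects, and we do not propose them as algorithms. The integer $k$ and the constant in Theorem 1 are not explicit. The rate in Theorem 3 contains an arbitrarily small loss in the exponent, and we prove no matching lower bound on the rate for $R\ge2$. Some lower bound on the densities is needed already for independent data [30], but it remains open how far the lower bound on $Q$ can be relaxed.

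---

# Supplement

## S1 General theorem for Gaussian approximation

In this section $\mathcal Y$ is any standard Borel space, $P_0$ is a law on $\mathcal Y^n$, and $\mu$ is a law on $\mathcal Y^m$. Constants are absolute.

For a function $v$ on $\mathcal Y^m$, write $v_t=v(Y_{t-m+1:t})$. Call $v$ *centred* if $E_0[v_t\mid Y_{1:t-1}]=0$ for $m\le t\le n$. Let $\mathcal R$ be a set of centred functions, and define $P_r$, for $r\in\mathcal R$, by
$$\frac{dP_r}{dP_0}=\prod_{t=m}^n(1+r_t).$$

**Assumption S1.** There are an integer $\lambda\ge\max(m,\log^2n)$ and numbers $\gamma\in[n^{-1/2},\lambda^{-4}]$ and $\kappa>0$ with the following properties.

**A.** $\|r\|_\infty\le\gamma$ for all $r\in\mathcal R$.

**B.** For $t>\lambda$, the law of $Y_{t-m+1:t}$ given $Y_{1:t-\lambda}$ under $P_0$ lies between $(1-\gamma)\mu$ and $(1+\gamma)\mu$.

**C.** There is a centred function $\phi$, with values in a Euclidean space and $|\phi|\le\kappa$ everywhere, such that every $r\in\mathcal R$ is within $\gamma^2$ in $L^2(\mu)$ of $\langle c,\phi\rangle$ for some $|c|\le1$.

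**Theorem S1.** *Under Assumption S1, the distance $\Delta^*$ between $(P_r)_{r\in\mathcal R}$ and the experiment $\sqrt n\,r+\xi$ in $L^2(\mu)$ is at most $C\lambda^5(\kappa+\sqrt n\gamma^2)$.*

**Proof.** We may assume that $n$ is large. Norms of functions are in $L^2(\mu)$, and norms of matrices are operator norms.

*Step 1: nested subspaces.* Let $w_l$ be orthonormal eigenvectors of $\int\phi\phi^\top d\mu$, with decreasing eigenvalues $\sigma_l\le\kappa^2$. For $\sigma_l>0$, the functions $e_l=\langle w_l,\phi\rangle/\sqrt{\sigma_l}$ are centred and orthonormal.

For $0\le j\le\bar j=\lfloor\log_2n\rfloor$, let $V_j$ be spanned by the $e_l$ with $\sigma_l>2^{-j}\kappa^2$, and let $P_j$ be the orthogonal projection onto $V_j$. Then $V_0=\{0\}$, and everywhere
$$\sum_{e_l\in V_j}e_l^2\le2^j . \tag{S1}$$
In particular $V=V_{\bar j}$ has dimension at most $n$. We identify $V$ with a Euclidean space through the basis $(e_l)$.

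Condition C gives $\|r-P_jr\|\le\gamma^2+2^{-j/2}\kappa$. Put $\bar r=P_{\bar j}r$ and $r^{(j)}=(P_j-P_{j-1})r$. Using also $\|r\|\le\gamma$, we obtain
$$\sqrt n\,\|r-\bar r\|\le C(\kappa+\sqrt n\gamma^2),\qquad(2^{j/2}+\sqrt n\gamma)\,\|r^{(j)}\|\le C(\kappa+\sqrt n\gamma^2). \tag{S2}$$

*Step 2: embedding.* Let $W$ be a real Brownian motion on $[0,\bar n]$, where $\bar n=n+\dim V$. Denote its law by $\mathbb P_0$ and its filtration by $(\mathcal F_s)$. Generate $Y_t$ as a measurable function of $Y_{1:t-1}$ and $W_t-W_{t-1}$, in such a way that $Y_{1:n}\sim P_0$.

Let $\mathbb P_r$ have density $\prod_t(1+r_t)$ relative to $\mathbb P_0$. Then $Y_{1:n}$ is sufficient for $(\mathbb P_r)$ and has law $P_r$.

By martingale representation, there are predictable processes $a^\circ$, with values in $V$, and $\eta$, depending on $r$, such that for $m\le t\le n$ and $v\in V$,
$$v_t=\int_{t-1}^t\langle a^\circ_s,v\rangle\,dW_s,\qquad r_t=\int_{t-1}^t\eta_s\,dW_s .$$
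The density of $\mathbb P_r$ is then $\exp(\int\alpha\,dW-\frac12\int\alpha^2ds)$, where
$$\alpha_s=\frac{\eta_s}{1+E_0[r_t\mid\mathcal F_s]}\quad\text{on }(t-1,t],$$
and $\alpha=0$ outside $(m-1,n]$. Note that $|\alpha-\eta|\le2\gamma|\eta|$.

*Step 3: truncation and linearisation.* By (S1) and Itô's isometry, every stopping time $\tau\in[t-1,t]$ satisfies
$$E_0\Big[\int_\tau^t|P_ja^\circ_s|^2ds\,\Big|\,\mathcal F_\tau\Big]\le2^j .$$
Apply Markov's inequality each time the integral has grown by $2^{j+1}$. Given $\mathcal F_{t-1}$, the integral over $(t-1,t]$ then reaches $\lambda2^j$ with probability at most $2^{-\lfloor\lambda/2\rfloor}$.

For $\lambda<t\le n$, let $a$ equal $a^\circ$ on $(t-1,t]$ until this first happens for some $j$, and zero afterwards. Set $a=0$ outside $(\lambda,n]$. Write $A_t=\int_{t-1}^ta_sa_s^\top ds$. For $\lambda<t\le n$,
$$0\preceq P_jA_tP_j\preceq\lambda2^j\,\mathrm{Id},\qquad E_0\Big[\int_{t-1}^t|a^\circ_s-a_s|^2ds\,\Big|\,\mathcal F_{t-1}\Big]\le n^{-4}. \tag{S3}$$

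Given $\mathcal F_{t-\lambda}$, the density of $\mathbb P_r$ relative to $\mathbb P_0$ on $\mathcal F_t$ lies between $(1-\gamma)^\lambda$ and $(1+\gamma)^\lambda$. Since $A_t\succeq0$, condition B, Itô's isometry and (S3) give
$$\big\|E_r[A_t\mid\mathcal F_{t-\lambda}]-\mathrm{Id}\big\|\le2\lambda\gamma\qquad(\lambda<t\le n). \tag{S4}$$

Next write
$$\alpha-\langle a,\bar r\rangle=(\alpha-\eta)+(\eta-\langle a^\circ,\bar r\rangle)+\langle a^\circ-a,\bar r\rangle .$$
The same comparison of measures, with Itô's isometry and condition B, shows that for $t>\lambda$ the square of this expression has integral over $(t-1,t]$ with $\mathbb P_r$-expectation at most $C(\gamma^4+\|r-\bar r\|^2+n^{-4})$. Each interval with $t\le\lambda$ contributes at most $C\gamma^2$. By (S2) and $\gamma\ge n^{-1/2}$,
$$E_r\int_0^{\bar n}(\alpha_s-\langle a_s,\bar r\rangle)^2ds\le C\lambda(\kappa+\sqrt n\gamma^2)^2 . \tag{S5}$$

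*Step 4: concentration.* Let $n_i=\lfloor2^{-i}n\rfloor$ and $t_i=n-n_i$. Block $i$ is the interval $(t_i,t_{i+1}]$, and $\hat A_i$ is the sum of the $A_t$ over it. Call a level $j\ge1$ *active* in block $i$ if $n_i\ge\lambda^82^j$.

For an active pair $(i,j)$, split the matrices $P_j(A_t-E_r[A_t\mid\mathcal F_{t-\lambda}])P_j$ in the block into residue classes modulo $\lambda$. Each class consists of at most $n_i/\lambda$ martingale differences under $\mathbb P_r$. By (S3) and (S4), their norms are at most $\lambda2^j$, and their predictable variation has norm at most $2^{j+1}n_i$.

By Freedman's inequality (Section S3), the sum over a class exceeds $2\sqrt{\lambda n_i2^j}$ in norm with probability at most $2ne^{-2\lambda/3}$. Summing over classes and using (S4), we find an event $\Omega$ with $\mathbb P_r(\Omega^c)\le n^{-5}$ on which every active pair satisfies
$$\big\|P_j\hat A_iP_j-(n_i-n_{i+1})P_j\big\|\le n_{i+1}\varepsilon_{ij},\qquad\varepsilon_{ij}=C\Big(\lambda^{3/2}\sqrt{2^j/n_i}+\lambda\gamma\Big). \tag{S6}$$
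The first $\lambda$ terms, for which $A_t=0$, are absorbed by the term $\lambda\gamma$. Note that $\lambda^2\varepsilon_{ij}\le C\lambda^{-1/2}$.

*Step 5: making the quadratic variation deterministic.* We construct a predictable $V$-valued process $b$, which does not depend on $r$, such that
$$\int_0^{\bar n}b_sb_s^\top ds=n\,\mathrm{Id}. \tag{S7}$$

Let $T_0=\mathrm{Id}$. Suppose that block $i$ has an active level, and let $P$ be the projection for the highest one. Let $\tau_i$ be the first time in the block at which $\|P\int_{t_i}^saa^\top P\|$ reaches $3n_i/4$, or $t_{i+1}$ if this does not happen. On the block, set
$$b_s=T_i^\top Pa_s\,\mathbf 1\{s\le\tau_i\}.$$
Define $C_i$ as the upper triangular Cholesky factor in
$$n_{i+1}C_i^\top C_i=n_i\,\mathrm{Id}-P\int_{t_i}^{\tau_i}a_sa_s^\top ds\,P ,$$
whose right side is positive definite, and put $T_{i+1}=C_iT_i$. By induction,
$$\int_0^{t_i}b_sb_s^\top ds=n\,\mathrm{Id}-n_iT_i^\top T_i . \tag{S8}$$

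Let $i^*$ be the first block with no active level. Set $b=0$ on $(t_{i^*},n]$, and $b_s=\sqrt{n_{i^*}}\,T_{i^*}^\top e_l$ on $(n+l-1,n+l]$ for $1\le l\le\dim V$. Then (S7) holds.

*Step 6: the cost of the correction.* Fix $j\ge1$ and $v\in V_j$. We claim that
$$E_r\int_0^{\bar n}\langle a_s-b_s,v\rangle^2ds\le C\lambda^8(2^j+n\gamma^2)\|v\|^2 . \tag{S9}$$
By (S3) and (S7), the integral never exceeds $4n^3\|v\|^2$, so $\Omega^c$ contributes a negligible amount. We work on $\Omega$, where (S6) implies that $\tau_i=t_{i+1}$ for all $i<i^*$.

Let $i_j$ be the first block in which $j$ is not active. Upper triangular matrices preserve $V_j$. For $i<i_j$, the restriction of $C_i$ to $V_j$ is the Cholesky factor of $(n_iP_j-P_j\hat A_iP_j)/n_{i+1}$. By (S6) and Lemma S2, it is within $2\lambda\varepsilon_{ij}$ of the identity. Multiplying these factors gives, for $1\le i\le i_j$,
$$\|(T_i-\mathrm{Id})P_j\|\le C\Big(\lambda^{5/2}\sqrt{2^j/n_i}+\lambda^3\gamma\Big)\le1 . \tag{S10}$$

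In a block $i<i_j$ we have $\langle a_s-b_s,v\rangle=\langle a_s,(\mathrm{Id}-T_i)v\rangle$ and $\|P_j\hat A_iP_j\|\le n_i$. There are at most $\lambda$ blocks, so by (S10) these blocks contribute at most $C\lambda^6(2^j+n\gamma^2)\|v\|^2$.

After time $t_{i_j}$ we bound $a$ and $b$ separately. By (S4), the expected integral of $\langle a,v\rangle^2$ is at most $2n_{i_j}\|v\|^2$. By (S7), (S8) and (S10), the integral of $\langle b,v\rangle^2$ equals $n_{i_j}\|T_{i_j}v\|^2\le4n_{i_j}\|v\|^2$. Since $n_{i_j}<\lambda^82^j$, this proves (S9).

Apply (S9) to each $r^{(j)}$. Minkowski's inequality, (S2) and (S5) give
$$\Big(E_r\int_0^{\bar n}(\alpha_s-\langle b_s,\bar r\rangle)^2ds\Big)^{1/2}\le C\lambda^5(\kappa+\sqrt n\gamma^2). \tag{S11}$$

*Step 7: conclusion.* Let $Z=\int_0^{\bar n}b\,dW$. By (S7) and Novikov's criterion, $E_0e^{\langle Z,v\rangle}=e^{n\|v\|^2/2}$ for all $v\in V$. So $Z\sim N(0,n\,\mathrm{Id})$ under $\mathbb P_0$. Define
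$$\frac{d\tilde{\mathbb P}_r}{d\mathbb P_0}=\exp\Big\{\langle Z,\bar r\rangle-\frac n2\|\bar r\|^2\Big\}.$$
For this family $Z$ is sufficient and has law $N(n\bar r,n\,\mathrm{Id})$. The family is thus equivalent to $\sqrt n\,\bar r+\xi$.

By (S7), the density above is the stochastic exponential of $\int\langle b,\bar r\rangle dW$. Girsanov's theorem gives
$$\mathrm{KL}(\mathbb P_r,\tilde{\mathbb P}_r)=\frac12E_r\int_0^{\bar n}(\alpha_s-\langle b_s,\bar r\rangle)^2ds .$$
Pinsker's inequality, (S11) and (D1) bound the distance from $(P_r)$ to $\sqrt n\,\bar r+\xi$. Finally, (S2) and (D3) replace $\bar r$ by $r$. ∎

## S2 Proofs of technical results

**Lemma S1.** *The following hold uniformly over $\theta\in\Theta$.*

**(a)** *For $1\le l\le t$, we have $|p_\theta(y_t\mid y_{1:t-1})-p_\theta(y_t\mid y_{t-l+1:t-1})|\le C\rho^l$.*

**(b)** *There are $\delta>0$ and $C$, depending only on $R,q,L$, with the following property. Let $\nu$ be a probability vector and $Q$ a transition matrix, both with entries at least $q$, and let $x_s\in[q/2,2L]^R$. At every complex point within supremum distance $\delta$ of $(\nu,Q,x_{1:t})$, the numbers $G_1,\dots,G_t$ are nonzero and $|G_t/G_{t-1}|\le C$.*

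**(c)** *Given any past, the last $l$ of the next $i\ge l$ observations have density $(1+O(\rho^{i-l}))g^{(l)}_\theta$. Suppose instead that each new observation is drawn from the predictive density given only the previous $m-1$. If $l\le m$ and $i\le2m$, the same holds with $\rho^{i-l}+m\rho^m$ in place of $\rho^{i-l}$.*

**Proof.** With logarithms and exponentials taken coordinatewise, define
$$v_1=\log\nu+\log x_1,\qquad v_{s+1}=\log x_{s+1}+\Psi(Q,v_s),\qquad\Psi(Q,v)=\log\frac{Q^\top e^v}{\mathbf 1^\top e^v}.$$
Then $G_s/G_{s-1}=\mathbf 1^\top e^{v_s}$. For real arguments as in (b), the $v_s$ stay in a fixed compact box.

The Jacobian of $\Psi$ in $v$ is $B=P-\mathbf 1w^\top$, where $w=e^v/\mathbf 1^\top e^v$ and $P$ is a stochastic matrix whose rows all dominate $qw$. Writing $\operatorname{osc}z=\max z-\min z$, we get
$$\operatorname{osc}(Bz)\le\rho\operatorname{osc}z,\qquad|Bz|_\infty\le\operatorname{osc}z .$$
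Any product of $l$ such matrices, or of averages of them, therefore has norm at most $C\rho^l$. The mean value theorem gives (a).

For (b), let $v_s$ be the real sequence and $v_s+z_s$ the sequence at the complex point. While $z_s$ is small, Taylor's formula gives
$$z_{s+1}=B_sz_s+O(\delta+|z_s|^2),\qquad z_1=O(\delta).$$
Summing the geometric series, $|z_{s+1}|\le C_1(\delta+\max_{i\le s}|z_i|^2)$. For small $\delta$, induction gives $|z_s|\le2C_1\delta$ for all $s$. Each ratio $G_s/G_{s-1}$ is then within $C\delta$ of a number in $[q/2,2L]$.

For (c), the conditional law of the hidden state at the start of the last $l$ observations is within $\rho^{i-l}$ of $p_Q$, by Doeblin's condition. Since $p_Q\ge q$, the first claim follows. By (a), truncating the past changes the joint density of at most $2m$ new observations by a factor $1+O(m\rho^m)$, which gives the second. ∎

The next perturbation bound is known, see [10]. We include its short proof.

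**Lemma S2.** *Let $E$ be a symmetric $p\times p$ matrix, let $\lambda\ge\log_2p+2$, and suppose that $4\lambda^2\|E\|<1$. The upper triangular Cholesky factor of $\mathrm{Id}+E$ is within $2\lambda\|E\|$ of $\mathrm{Id}$.*

**Proof.** Let $\mathcal T$ keep the strict upper triangle of a matrix and half of its diagonal. By repeated halving, the strict upper triangle is a sum of $\lceil\log_2p\rceil$ matrices, each made of blocks in disjoint rows and columns. Hence $\|\mathcal TX\|\le\lambda\|X\|$ for every $X$.

Let $\mathrm{Id}+X(s)$ be the Cholesky factor of $\mathrm{Id}+sE$, for $s\in[0,1]$. Then $X=\mathcal T(sE-X^\top X)$, so that $\|X\|\le\lambda(\|E\|+\|X\|^2)$. If $E\ne0$, this excludes the value $\|X\|=2\lambda\|E\|$. Since $X(0)=0$ and $X$ is continuous, the result follows. ∎

## S3 Key results from literature

**Cartan's theorem on bounded division** [18, Chapter II, Section D]. Let $\Delta_1,\dots,\Delta_p$ be holomorphic on an open neighbourhood $\mathcal O$ of $\vartheta_0\in\mathbb C^N$. There are a smaller neighbourhood $\mathcal O'$ and a constant $C$ with the following property. If $H$ is bounded and holomorphic on $\mathcal O$, and its germ at $\vartheta_0$ lies in the ideal generated by the $\Delta_i$, then $H=\sum_iA_i\Delta_i$ on $\mathcal O'$, with $A_i$ holomorphic and $\sup_{\mathcal O'}|A_i|\le C\sup_{\mathcal O}|H|$.

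**John's theorem** [21]. Every $N$-dimensional real normed space has a Euclidean norm $|\cdot|$ with $|v|\le\|v\|\le\sqrt N|v|$. Apply this to a space of bounded functions with the supremum norm, and let $\phi=(\phi_1,\dots,\phi_N)$ be an orthonormal basis. Then $|\phi|\le\sqrt N$ everywhere, and each $v$ equals $\langle c,\phi\rangle$ with $|c|\le\|v\|_\infty$.

**Freedman's inequality for matrices** [32, Theorem 1.2]. Let $X_i$ be symmetric $p\times p$ martingale differences with $\|X_i\|\le b$ and $\|\sum_iE[X_i^2\mid\mathcal F_{i-1}]\|\le\sigma^2$ almost surely. Then for $x>0$,
$$P\Big(\Big\|\sum_iX_i\Big\|\ge x\Big)\le2p\exp\Big(-\frac{x^2/2}{\sigma^2+bx/3}\Big).$$
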